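# Wave equations with log-Lipschitz or Zygmund time dependence in rough media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_t^2u-\operatorname{div}(A(t,x)\nabla u)=F$ when $A$ is log-Lipschitz or Zygmund in time. The known well-posedness theorems for these classes require about one derivative of $A$ in $x$. We show that none is needed. We also answer a question of Colombini, Del Santo, Fanelli and Métivier: for coefficients that are Zygmund in $(t,x)$, the only Sobolev space without loss of derivatives is $H^{1/2}\times H^{-1/2}$. For $0<s<1$ we determine the loss in $H^s\times H^{s-1}$, up to a constant factor in time. Mixed regularity $C^\beta_tC^\alpha_x$ with $\alpha+\beta>1$ yields finite-energy solutions. Finally, we prove backward uniqueness for parabolic equations with coefficients that are Osgood in time and measurable in space.

## 1. Introduction

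### 1.1 The problem and the known results

Let $L=\partial_t^2-\operatorname{div}(A(t,x)\nabla)$ on $\mathbb R\times\mathbb R^d$, where $A$ is measurable and Hermitian, with $\lambda\le A\le\lambda^{-1}$. Write $\mathcal H^s=H^s\times H^{s-1}$ and $u[t]=(u(t),\partial_tu(t))$. For $K\ge1$, consider the conditions

$$\|A(t+h)-A(t)\|_{L^\infty_x}\le Kh\log(e/h)\qquad(0<h\le1),\tag{LL}$$

$$\|A(t+h)+A(t-h)-2A(t)\|_{L^\infty_x}\le Kh\qquad(h>0).\tag{Z}$$

It is classical that (Z) implies (LL), with constant $C(\lambda)K$.

If $A$ is Lipschitz in $t$, the Cauchy problem is well posed in $\mathcal H^1$ with no regularity in $x$ [HS]. If $A$ is independent of $x$, then (LL) gives a finite loss of derivatives [CDGS], this loss does occur [CC], and (Z) gives no loss [T]. For $x$-dependent coefficients, the best results I know are the following.

| Source | In $t$ | In $x$ | Conclusion |
|---|---|---|---|
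| Colombini–Lerner [CL]; see also [CM] | log-Lipschitz | log-Lipschitz | loss linear in time |
| Colombini–Del Santo–Fanelli–Métivier [CDFM2] | log-Zygmund | log-Lipschitz | loss linear in time |
| The same authors [CDFM1] | Zygmund | Zygmund | no loss in $\mathcal H^{1/2}$ |
| Colombini–Del Santo–Fanelli [CDF] | Zygmund | Lipschitz | no loss for a range of $s$ |

Two questions remain.

1. Is the spatial regularity needed under (LL) or (Z)?
2. For coefficients that are Zygmund in $(t,x)$, does well-posedness hold in $\mathcal H^s$ for some $s\ne\frac12$?

The second question is raised in the introduction of [CDFM1], and [CDF] describes it as "largely open". We answer both.

### 1.2 Results

Weak solutions are defined in §2. They include all finite-energy solutions, so the estimates below hold in particular as a priori estimates for test functions.

**Theorem 1.** *Assume* (LL). *Then weak solutions of the Cauchy problem for $Lu=F$ are unique.*

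*(a) There is $\kappa=C(\lambda)K$ with the following property. Let $0<s<1$ and $\kappa T<s$. For all data for which the right side below is finite at $t=T$, there is a weak solution on $[0,T]$, and*

$$\|u[t]\|_{\mathcal H^{s-\kappa t}}\le C\Big(\|u[0]\|_{\mathcal H^s}+\int_0^t\|F(\tau)\|_{H^{s-1-\kappa\tau}}\,d\tau\Big).\tag{1.1}$$

*(b) Suppose also that $A\in C^\beta(\mathbb R;C^\alpha(\mathbb R^d))$, with $\alpha,\beta\in(0,1)$ and $\alpha+\beta>1$. Then for each $1\le s<\alpha+\beta$ there is $\kappa$ such that the same conclusion holds whenever $\kappa T<\beta$.*

*The constants depend on $A$ only through the stated bounds.*

In (b), data in $\mathcal H^s$ with $s>1$ give finite-energy solutions for a positive time. To state the Zygmund results, put

$$\Phi_t(s)=\tfrac12+\min_\pm\, e^{\pm t}\big(s-\tfrac12\big)\qquad(t\ge0).$$

For $t>0$ we have $\Phi_t(s)<s$ unless $s=\frac12$.

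**Theorem 2.** *Assume* (Z).

*(a) For $u[0]\in\mathcal H^{1/2}$ and $F\in L^1_{\rm loc}([0,\infty);H^{-1/2})$ there is a unique global weak solution. It is continuous in $\mathcal H^{1/2}$, and with $C=C(\lambda)$,*

$$\|u[t]\|_{\mathcal H^{1/2}}\le Ce^{CKt}\Big(\|u[0]\|_{\mathcal H^{1/2}}+\int_0^t\|F\|_{H^{-1/2}}\Big).$$

*(b) There is $\nu=C(\lambda)K$ with the following property. If $0<s<1$ and $\Phi_{\nu T}(s)>0$, then data in $\mathcal H^s$ give a weak solution of $Lu=0$ on $[0,T]$, and*

$$\|u[t]\|_{\mathcal H^{\Phi_{\nu t}(s)}}\le C\|u[0]\|_{\mathcal H^s}.$$

**Theorem 3.** *(a) For every $d\ge1$ there is a scalar coefficient $A$, Zygmund jointly in $(t,x)$, with the following property. Let $t>0$ and $0<s\le1$. If*

$$\|u(t)\|_{H^r}\le C\|u[0]\|_{\mathcal H^s}$$

*for all solutions of $Lu=0$ with $C_c^\infty$ data, then $r\le\Phi_t(s)$. Moreover, there is no real $s\ne\frac12$ for which the problem is well posed in $\mathcal H^s$ without loss.*

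*(b) Already for $d=1$, the upper limits $1$ and $\alpha+\beta$ in Theorem 1 cannot be increased.*

Theorems 1(a) and 2 assume no regularity in $x$. Their proofs are abstract, so they also apply to arbitrary open sets and to Maxwell's equations. Theorem 1 is local in time, as is the theorem of [CL]. I do not treat lower-order terms in $L$, or the weaker time condition of [CDFM2]. A companion theorem on backward uniqueness is stated and proved in §7.

### 1.3 Method and credit

The starting point is an idea of Bechtel [Be] from parabolic maximal regularity. He uses the Acquistapace–Terreni formula [AT] to compare the equation with one that is simpler in time. He measures the difference of the coefficients in a shifted Sobolev norm, and he obtains the spatial regularity that pays for the shift from the commutator $[|\nabla|^\alpha,A]$. This leads to the parabolic condition $2\beta+\alpha>1$.

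We transfer this scheme to hyperbolic equations. Formula (3.3) replaces the Acquistapace–Terreni formula, and the same commutator leads to the condition $\alpha+\beta>1$. The comparison costs one derivative. That derivative is available even for measurable coefficients, because the energy estimate and its dual are exactly one derivative apart.

Several other ideas are borrowed. Linking the mollification scale to the frequency comes from [CDGS], and the telescoping argument is of Bona–Smith type [BS]. In §5 we extend a Zygmund function to the plane with bounded $\bar\partial$-derivative, as in the theory of quasiconformal flows [R]. We then build an energy from an elliptic problem in imaginary time, in the spirit of the Calderón projectors of [GW].

## 2. The abstract equation

Let $D$ be a self-adjoint operator on a complex Hilbert space $X$. Inner products are linear in the first slot. Put $\langle D\rangle=(1+D^2)^{1/2}$, and let $X_\sigma$ be the associated scale, with norms $\|x\|_\sigma=\|\langle D\rangle^\sigma x\|$.

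Let $N(t)$ be bounded and self-adjoint, with $\lambda\le N(t)\le\lambda^{-1}$, and put $M=N^{-1}$. We study

$$w'=iDN(t)w+f.\tag{2.1}$$

Conditions (LL) and (Z) now refer to the operator norm of $N$ on $X$.

Since $N(t)$ need not act on $X_\sigma$ for $\sigma<0$, we interpret $Nw$ through Young's integral [Y]. If $N\in C^\eta$ and $W\in C^\theta$ with $\eta+\theta>1$, the Riemann–Stieltjes integral $\int N\,dW$ exists. For $t_0\in[t_1,t_2]$ it satisfies

$$\Big\|\int_{t_1}^{t_2}N\,dW-N(t_0)\big(W(t_2)-W(t_1)\big)\Big\|\le C[N]_{C^\eta}[W]_{C^\theta}(t_2-t_1)^{\eta+\theta}.\tag{2.2}$$

Under (LL), every $\eta<1$ is allowed.

**Definition.** Let $f\in L^1(0,T;X_{-1})$. A function $w\in C([0,T];X_{-1})$ is a *weak solution* of (2.1) if $W(t)=\int_0^tw$ belongs to $C^\theta([0,T];X)$ for some $\theta>0$, and

$$w(t)=w(0)+iD\int_0^tN\,dW+\int_0^tf.\tag{2.3}$$

For $w\in L^2(0,T;X)$ we may take $\theta=\frac12$, and (2.3) is the usual distributional equation.

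**The wave equation.** Take $X=L^2\oplus\overline{\nabla H^1}\subset L^2(\mathbb R^d;\mathbb C^{1+d})$. The orthogonal projection $\Pi$ onto $X$ is a Fourier multiplier. Put

$$iD(p,g)=(\operatorname{div}g,\nabla p),\qquad N(t)=\Pi\operatorname{diag}(1,A(t))|_X,\qquad f=(F,0).$$

Then $D^2=-\Delta$ on $X$, so $X_\sigma$ carries the $H^\sigma$ norm. We call $u$ a weak solution of $Lu=F$ if $w=(\partial_tu,\nabla u)$ is a weak solution of (2.1).

Conversely, let $w=(p,g)$ be a weak solution with $g(0)=\nabla u_0$, and set $u=u_0+\int_0^tp$. The second component of (2.3) says that $g=\nabla u$. For $0\le r\le2$,

$$\|u[t]\|_{\mathcal H^r}\lesssim\|w(t)\|_{r-1}+\|u_0\|_{H^{-1}}+\int_0^t\|w\|_{-1}.$$

It therefore suffices to prove Theorems 1 and 2 for (2.1), with $X_{s-1}$ in place of $\mathcal H^s$.

The same construction of $X$, $D$ and $N$ works on any open set, with Dirichlet or Neumann conditions. Maxwell's equations have the form (2.1) with $N=\operatorname{diag}(\varepsilon^{-1},\mu^{-1})$.

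**Lemma 4.** *Let $N\in C_b^\infty(\mathbb R;\mathcal L(X))$ and $\|N'\|\le\ell$, where $\ell\ge1$. There is a strongly continuous evolution family $U(t,\tau)$, on $X$ and on $X_{-1}$, with the following properties.*

*(i) For $x\in X$, the function $U(\cdot,\tau)x$ lies in $C(X)\cap C^1(X_{-1})$ and solves (2.1) with $f=0$. Every $w$ in this class satisfies*

$$w(t)=U(t,\tau)w(\tau)+\int_\tau^tU(t,r)(w'-iDNw)(r)\,dr.$$

*(ii) If $N(\tau)x\in X_1$, then $w=U(\cdot,\tau)x$ is classical, meaning that $w\in C^1(X)$ and $Nw\in C(X_1)$.*

*(iii) Put $I(t,\tau)=\int_\tau^tU(r,\tau)\,dr$. For $-1\le\sigma\le0$, with $C=C(\lambda)$,*

$$\|U(t,\tau)\|_{X_\sigma\to X_\sigma}+\|I(t,\tau)\|_{X_{-1}\to X}\le Ce^{C\ell|t-\tau|}.$$

*Proof.* We use Kato's theorem [P, Ch. 5, Thm. 4.8]. It states that a stable family of generators with a common domain, strongly $C^1$ on that domain, generates an evolution family. Data in the common domain give $C^1$ solutions that are continuous in the graph norm.

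The operator $iN(t)D$ has domain $X_1$ and is skew-adjoint for the inner product $\langle M(t)\cdot,\cdot\rangle$, which is Lipschitz in $t$. Thus this family and its bounded perturbation $iND+N'M$ are stable in both time directions. Let $V$ and $\widetilde V$ be their evolution families, and put

$$U(t,\tau)=M(t)\widetilde V(t,\tau)N(\tau).$$

This gives classical solutions of $w'=iDNw$, as in (ii). For such $w$, and for $z=V(\cdot,\tau)g$ with $g\in X_1$,

$$\frac d{dt}\langle Nw,w\rangle=\langle N'w,w\rangle,\qquad\frac d{dt}\langle Mz,z\rangle=\langle M'z,z\rangle.$$

Hence $U$ and $V$ are bounded on $X$ by $Ce^{C\ell|t-\tau|}$. The first assertion of (i) follows by density.

For $w\in C(X)\cap C^1(X_{-1})$ and $z$ as above,

$$\frac d{dt}\langle w,z\rangle=\langle w'-iDNw,z\rangle.\tag{2.4}$$

This gives uniqueness in that class, and $U(t,\tau)=V(\tau,t)^*$. The function $Dz$ belongs to that class and solves the homogeneous equation, so $DV=UD$ on $X_1$. Thus $V$ obeys the same bound on $X_1$, and by duality $U$ obeys it on $X_{-1}$. Interpolation gives the bound on $X_\sigma$. Integrating (2.4) gives the formula in (i).

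To bound $I$, write $x\in X$ as $x=x_0+Dg$, where $x_0=\langle D\rangle^{-2}x$ and $g=Dx_0\in X_1$. Then $\|x_0\|+\|g\|\le2\|x\|_{-1}$. The term $Ix_0$ is controlled by the bound for $U$ on $X$. With $z=V(\cdot,\tau)g$, the other term is

$$I(t,\tau)Dg=\int_\tau^tDz=-i\int_\tau^tMz'=-i\big[Mz\big]_\tau^t+i\int_\tau^tM'z,$$

and it is controlled by the bound for $V$ on $X$. ∎

## 3. Proof of Theorem 1(a) and of uniqueness

Fix $\rho\in C_c^\infty(0,1)$ with $\rho\ge0$ and $\int\rho=1$. For $j\ge1$ put

$$\rho_j=2^j\rho(2^j\cdot),\qquad N_j=\rho_j*N,\qquad G_j=N_{j+1}-N_j.$$

By (LL),

$$\|N_j'\|+2^j\|N_j-N\|+2^j\|G_j\|\le CKj.\tag{3.1}$$

Let $U_j$ and $I_j$ be the operators of Lemma 4 for $N_j$. Unless indicated otherwise, they are evaluated at $(t,\tau)$, and $h=t-\tau\in[0,T]$. With $\kappa_0=C(\lambda)K$, Lemma 4 gives

$$\|U_j\|_{X_\sigma\to X_\sigma}+\|I_j\|_{X_{-1}\to X}\le C2^{\kappa_0jh}\qquad(-1\le\sigma\le0).\tag{3.2}$$

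**Step 1: comparison.** By Lemma 4(i), for $x\in X$,

$$(U_{j+1}-U_j)x=\int_\tau^tU_{j+1}(t,r)\,iDG_j(r)\,U_j(r,\tau)x\,dr.\tag{3.3}$$

Integrating in $t$ gives the same formula for $I_{j+1}-I_j$, with $I_{j+1}(t,r)$ in place of $U_{j+1}(t,r)$. We estimate $U_j$ on $X$ and $U_{j+1}$ on $X_{-1}$. Since $Kjh\le2^{Kjh}$, we obtain, with $\kappa=2\kappa_0+K$,

$$\|U_{j+1}-U_j\|_{X\to X_{-1}}+\|I_{j+1}-I_j\|_{X\to X}\le C2^{-j+\kappa jh}.\tag{3.4}$$

If $\kappa T<1$, the limit $U=\lim U_j:X\to X_{-1}$ therefore exists, uniformly in $(t,\tau)$, and

$$\|U-U_m\|_{X\to X_{-1}}\le C2^{-m+\kappa mh}.$$

**Step 2: Sobolev bounds.** Let $P_k=\mathbf 1_{[2^{k-1},2^k)}(\langle D\rangle)$ for $k\ge1$, and let $x=P_kx$. For $m\le k$,

$$\|P_mUx\|\le2^m\big(\|U_kx\|_{-1}+\|(U-U_k)x\|_{-1}\big)\le C2^{m-k}2^{\kappa kh}\|x\|.\tag{3.5}$$

For $m>k$ we use $\|P_mUx\|\le\|U_mx\|+2^m\|(U-U_m)x\|_{-1}$. This gives

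$$\|P_mUx\|\le C2^{-\sigma_*(m-k)}2^{\kappa mh}\|x\|\tag{3.6}$$

with $\sigma_*=0$. We keep $\sigma_*$ in the notation because §4 will improve it. Together, (3.5) and (3.6) say that

$$2^{m(\sigma-\kappa h)}\,\|P_mUP_k\|\,2^{-k\sigma}\le C\begin{cases}2^{-(k-m)(1+\sigma-\kappa h)},&m\le k,\\2^{-(m-k)(\sigma_*-\sigma)},&m>k.\end{cases}$$

Fix $\sigma<\sigma_*$ with $\sigma-\kappa T>-1$. Apply the last bound with $\sigma-\kappa\tau$ in place of $\sigma$. Schur's test gives

$$\|U(t,\tau)x\|_{\sigma-\kappa t}\le C\|x\|_{\sigma-\kappa\tau}\qquad(0\le\tau\le t\le T).\tag{3.7}$$

We extend $U$ by density. Then

$$w(t)=U(t,0)w_0+\int_0^tU(t,\tau)f(\tau)\,d\tau\tag{3.8}$$

is continuous in $X_{-1}$ and satisfies the required estimate, with $\sigma=s-1$.

**Step 3: (3.8) is a weak solution.** Choose $0<\theta<1-\kappa T+\min(\sigma,0)$. Let $x=P_kx$, and put $W_j=I_j(\cdot,\tau)x$ on $[\tau,T]$. In this step, $h=T-\tau$.

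By (3.2) and (3.4), the $X$-valued function $W_{j+1}-W_j$ has supremum at most $C2^{-j+\kappa jh}\|x\|$ and Lipschitz constant at most $C2^{\kappa jh}\|x\|$. The function $W_k$ obeys the same two bounds with $j=k$, because $\|x\|_{-1}\lesssim2^{-k}\|x\|$. Hence $W_j$ converges in $C^\theta([\tau,T];X)$ to $W=\int_\tau^{\,\cdot}U(r,\tau)x\,dr$, and

$$\|W\|_{C^\theta}\le C2^{k(\theta+\kappa h-1)}\|x\|.$$

Also $N_j\to N$ in $C^\eta$ for every $\eta<1$. By (2.2) we may pass to the limit in

$$U_j(t,\tau)x=x+iD\int_\tau^tN_j\,dW_j.$$

Summing over $k$ extends the limiting identity to every $x\in X_{\sigma-\kappa\tau}$, with $\|W\|_{C^\theta}\le C\|x\|_{\sigma-\kappa\tau}$ uniformly in $\tau$.

This treats the first term of (3.8). For the second, take $x=f(\tau)$, extend $W$ by zero to $[0,\tau]$, and integrate in $\tau$. The Young integral commutes with this integration, by dominated convergence applied to its Riemann sums.

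**Step 4: uniqueness.** Let $w$ be a weak solution on any interval $[0,T]$, with $w(0)=0$ and $f=0$. Put $Y(t)=\int_0^tN\,dW$, and extend $w$, $W$ and $Y$ by zero to negative times. Then $w=iDY$.

The function $v_j=\rho_j*w=\rho_j'*W$ lies in $C^1([0,T];X)$ and vanishes at $0$. It satisfies $v_j'=iDN_jv_j+iDR_j$, where

$$R_j(t)=\int\rho_j'(r)\Big[Y(t-r)-Y(t)-N_j(t)\big(W(t-r)-W(t)\big)\Big]dr.$$

By (3.1), and by (2.2) with $\eta=1-\theta/2$, the bracket is $O(2^{-j(1+\theta/2)})$ in $X$. Thus $\|R_j\|\le C2^{-j\theta/2}$. Lemma 4(i) and (3.2) give

$$\|v_j(t)\|_{-1}\le C2^{j(\kappa_0t-\theta/2)}.$$

Since $v_j(t)\to w(t)$ in $X_{-1}$, we get $w(t)=0$ for $t\le\theta/(4\kappa_0)$. Iterating with the same $\theta$ gives $w=0$. ∎

## 4. Proof of Theorem 1(b)

Given $0\le\sigma=s-1<\alpha+\beta-1$, choose $b<a<\alpha$ such that

$$\sigma<\sigma_*:=b+\beta-1.$$

It suffices to prove (3.6) with this $\sigma_*$ and a larger $\kappa$. Steps 2 and 3 of §3 then apply unchanged.

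**The commutator.** Let $\gamma\in\{a,b\}$ and $G\in C^\alpha(\mathbb R^d)$. The kernel of $[|\nabla|^\gamma,G]$ is a constant multiple of $(G(x)-G(y))|x-y|^{-d-\gamma}$. It is dominated by an integrable convolution kernel, so

$$\big\|[|\nabla|^\gamma,G]\big\|_{L^2\to L^2}\le C\|G\|_{C^\alpha}.$$

This is the estimate of [Be, Lemma 6.1]. Since $\Pi$ commutes with $|\nabla|^\gamma$, the operator $N(t)$ preserves $X_\gamma$. Moreover, $t\mapsto[|D|^\gamma,N(t)]$ is bounded and $\beta$-Hölder with values in $\mathcal L(X)$. Together with (3.1), this gives

$$\|N_j'x\|_\gamma+2^j\|G_jx\|_\gamma\le C\big(Kj\|x\|_\gamma+2^{j(1-\beta)}\|x\|\big).\tag{4.1}$$

The large factor $2^{j(1-\beta)}$ multiplies only the lower norm, so it will not enter a Gronwall exponent.

Both $N_j$ and $N_j^{-1}$ are uniformly bounded on $X_\gamma$. For the inverse, use $N_j^{-1}=\lambda\sum_n(1-\lambda N_j)^n$. The commutator of the $n$-th term with $|D|^\gamma$ has norm at most $Cn(1-\lambda^2)^{n-1}$, which is summable.

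**Lemma 5.** *There is $\kappa_1$ such that, for all $j$ and all $x\in X_b$,*

$$\|U_jx\|_b\le C2^{\kappa_1jh}\big(\|x\|_b+2^{j(1-\beta)}\|x\|\big).$$

*Proof.* Write $N$ for $N_j$. The operator $B=DN(t)$, with domain $M(t)X_1$, is self-adjoint for $\langle N(t)\cdot,\cdot\rangle$. Interpolation between the exponents $0$ and $1$ gives $\|\langle B\rangle^\gamma x\|\approx\|Nx\|_\gamma$. The preceding paragraph and duality then give

$$\|\langle B\rangle^\gamma x\|\approx\|x\|_\gamma\qquad(\gamma=a,\ b,\ -a),\tag{4.2}$$

uniformly in $j$ and $t$. For $r\ge1$ define

$$S=B^2(B^2+r^2)^{-1},\qquad J=1-S,\qquad Z=rB(B^2+r^2)^{-1},\qquad q_r(t,x)=\langle NSx,x\rangle.$$

We first compute $\partial_tq_r$. Let $R=(D-irM)^{-1}=N(B-ir)^{-1}$. Then

$$rR=N(Z+iJ),\qquad rR^*=N(Z-iJ),\qquad R'=-irRMN'MR.$$

Since $q_r=\langle Nx,x\rangle-r\operatorname{Im}\langle Rx,x\rangle$, we obtain

$$\begin{aligned}\partial_tq_r&=\langle N'x,x\rangle+\langle N'Zx,Zx\rangle-\langle N'Jx,Jx\rangle\\&=\langle N'Sx,Sx\rangle+\langle N'Zx,Zx\rangle+2\operatorname{Re}\langle N'Jx,Sx\rangle.\end{aligned}\tag{4.3}$$

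At a spectral value $\xi$ of $B$, the symbols of $S$, $Z$ and $J$ are bounded, up to constants, by

$$\min(1,\langle\xi\rangle^2/r^2),\qquad\min(1,\langle\xi\rangle/r),\qquad\min(1,r^2/\langle\xi\rangle^2).$$

Since $0<b<a<1$, the spectral theorem and (4.2) yield

$$\int_1^\infty\Big[r^{2b}\big(\|Sx\|^2+\|Zx\|^2\big)+r^{2(b-a)}\|Jx\|_a^2+r^{2(b+a)}\|Sx\|_{-a}^2\Big]\frac{dr}r\le C\|x\|_b^2.\tag{4.4}$$

Let $w$ be a classical solution of $w'=iBw$. It is locally bounded in $X_b$. By the spectral theorem again,

$$E(t):=\langle Nw,w\rangle+\int_1^\infty r^{2b}q_r(t,w)\frac{dr}r\approx\|w\|_b^2.$$

Because $S$ commutes with $B$, we have $\frac d{dt}q_r(t,w(t))=(\partial_tq_r)(t,w(t))$.

Bound the first two terms in the last line of (4.3) using (3.1). Bound the third by $2\|N'Jw\|_a\|Sw\|_{-a}$ and apply (4.1). The Cauchy–Schwarz inequality, (4.4), and $\int_1^\infty r^{2(b-a)}\,dr/r<\infty$ show that $E$ is absolutely continuous, with

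$$|E'|\le C\big(KjE+2^{j(1-\beta)}\|w\|E^{1/2}\big).$$

Gronwall's inequality and (3.2) prove the lemma for classical data. These are dense in $X_b$. ∎

Now let $x=P_kx$. In (3.3), estimate $U_{j+1}$ on $X_{b-1}$ by (3.2), and estimate $G_jU_jx$ in $X_b$ by (4.1) and Lemma 5. After increasing $\kappa$, we obtain

$$\|U_jx\|_b+2^j\|(U_{j+1}-U_j)x\|_{b-1}\le C2^{\kappa jh}\big(2^{kb}+2^{j(1-\beta)}\big)\|x\|.$$

If $\kappa T<\beta$, the differences can be summed over $j\ge m$. For $m>k$ this gives

$$\begin{aligned}\|P_mUx\|&\le C2^{-mb}\|U_mx\|_b+C2^{m(1-b)}\|(U-U_m)x\|_{b-1}\\&\le C2^{\kappa mh}\big(2^{-(m-k)b}+2^{-m\sigma_*}\big)\|x\|.\end{aligned}$$

Since $0<\sigma_*<b$, this implies (3.6). ∎

## 5. Proof of Theorem 2

**Lemma 6.** *Suppose that $N\in C_b^\infty$ satisfies* (Z), *and that $D$ and $D^{-1}$ are bounded. Then every solution of $w'=iDNw$ satisfies*

$$\big\||D|^{-1/2}w(t)\big\|\le Ce^{CK|t-\tau|}\big\||D|^{-1/2}w(\tau)\big\|,$$

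*where $C$ depends only on $\lambda$.*

*Proof.* **Step 1: extension to complex time.** Let $\varphi$ be the standard Gaussian density. For $\eta\in\mathbb R$ put

$$\Gamma(t,\eta)=\int N(t-\eta y)\varphi(y)\,dy,$$

$$\widetilde N=\Gamma+i\eta\,\partial_t\Gamma=\int N(t-\eta y)(\varphi+i\varphi')(y)\,dy.$$

Then $\widetilde N(t,0)=N(t)$ and $\|\widetilde N\|\le C$. Since $\partial_t\Gamma$ is self-adjoint, $\operatorname{Re}\widetilde N=\Gamma\ge\lambda$. The identity $\partial_\eta\Gamma=\eta\,\partial_t^2\Gamma$ gives

$$\mu:=(\partial_t+i\partial_\eta)\widetilde N=2i\eta\,\partial_t^2\Gamma-\eta^2\partial_t^3\Gamma.$$

The function $\varphi''$ is even and has integral zero. Hence

$$\eta^2\partial_t^2\Gamma=\frac12\int\big(N(t+\eta y)+N(t-\eta y)-2N(t)\big)\varphi''(y)\,dy,$$

and (Z) gives $\|\partial_t^2\Gamma\|\le CK/|\eta|$. Next, $\partial_t^3\Gamma(\cdot,\eta)$ is the convolution of $\partial_t^2\Gamma(\cdot,\eta/\sqrt2)$ with the derivative of a Gaussian of variance $\eta^2/2$. So $\|\partial_t^3\Gamma\|\le CK/\eta^2$. Therefore

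$$\|\mu\|\le CK.\tag{5.1}$$

**Step 2: an elliptic problem in $\eta$.** Write $\|\cdot\|_{L^2}$ for the norm of $L^2(\mathbb R_\eta;X)$. On this space, $\mathcal K=D^{-1}\partial_\eta$ is skew-adjoint with domain $H^1(\mathbb R;X)$. Hence $\mathcal K+\widetilde N(t,\cdot)$ is invertible, and its inverse has norm at most $1/\lambda$.

We will use the trace inequality

$$\big\||D|^{-1/2}\phi(0\pm)\big\|^2\le2\|D^{-1}\partial_\eta\phi\|_{L^2(\mathbb R_\pm)}\|\phi\|_{L^2(\mathbb R_\pm)}\qquad\big(\phi\in H^1(\mathbb R_\pm;X)\big).\tag{5.2}$$

It follows by integrating $\partial_\eta\langle|D|^{-1}\phi,\phi\rangle$. Define

$$\psi_0(t,\eta)=\operatorname{sgn}(\eta)\,e^{-|\eta||D|}\mathbf 1_{(0,\infty)}(\eta D)\,w(t),\qquad\psi=\psi_0-(\mathcal K+\widetilde N)^{-1}(\widetilde N-1)\psi_0.$$

Put $\psi_\pm=\psi(t,0\pm)$. Since $D^{-1}\partial_\eta\psi_0+\psi_0=0$ for $\eta\ne0$, and $\psi_0$ has jump $w(t)$ at $0$,

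$$D^{-1}\partial_\eta\psi+\widetilde N\psi=0\quad(\eta\ne0),\qquad\psi_+-\psi_-=w(t).\tag{5.3}$$

We have $\|\psi\|_{L^2}\le C\|\psi_0\|_{L^2}$ and $\|\psi_0\|_{L^2}^2=\frac12\||D|^{-1/2}w\|^2$. Conversely, (5.2) and (5.3) give $\||D|^{-1/2}w\|\le C\|\psi\|_{L^2}$.

Integrating $\partial_\eta\langle D^{-1}\psi,\psi\rangle$ over both half-lines now shows that

$$\mathcal E(t):=\langle D^{-1}\psi_+,\psi_+\rangle-\langle D^{-1}\psi_-,\psi_-\rangle=2\operatorname{Re}\int\langle\widetilde N\psi,\psi\rangle\,d\eta.$$

Consequently $\mathcal E\approx\|\psi\|_{L^2}^2\approx\||D|^{-1/2}w\|^2$.

**Step 3: the derivative of $\mathcal E$.** Since $N\in C_b^\infty$, the map $t\mapsto\widetilde N(t,\cdot)$ is $C^1$ in the supremum norm. By (5.1), $\partial_\eta\widetilde N$ is also bounded. Thus $\psi$ is $C^1$ in $t$ with values in $H^1(\mathbb R_\pm;X)$, and

$$\zeta:=(\partial_t+i\partial_\eta)\psi=\partial_t\psi-iD\widetilde N\psi\qquad(\eta\ne0)$$

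belongs to $H^1$ on each half-line. Its jump at $\eta=0$ is $w'-iDNw=0$. So $\zeta\in H^1(\mathbb R;X)$.

Applying $\partial_t+i\partial_\eta$ to (5.3) gives

$$(\mathcal K+\widetilde N)\zeta=-\mu\psi.$$

By (5.1), $\|\zeta\|_{L^2}+\|\mathcal K\zeta\|_{L^2}\le CK\|\psi\|_{L^2}$. By (5.2),

$$\big\||D|^{-1/2}\zeta(t,0)\big\|\le CK\mathcal E^{1/2}.$$

Finally, $\partial_t\psi_\pm=iDN\psi_\pm+\zeta(t,0)$ and $\operatorname{Re}\langle iN\psi_\pm,\psi_\pm\rangle=0$. Therefore

$$|\mathcal E'|=2\big|\operatorname{Re}\langle D^{-1}\zeta(t,0),w\rangle\big|\le CK\mathcal E.$$

Gronwall's inequality completes the proof. ∎

**Proof of Theorem 2(a).** First let $N\in C_b^\infty$ satisfy (Z), and let $D$ be arbitrary. Put $D_n=f_n(D)$, where

$$f_n(\xi)=\operatorname{sgn}(\xi)\min\big(n,\max(|\xi|,1/n)\big),\qquad\operatorname{sgn}0=1.$$

Then $D_n$ and $D_n^{-1}$ are bounded, $|f_n(\xi)|\le\langle\xi\rangle$, and $f_n(\xi)\to\xi$.

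Let $U^{(n)}$ and $V^{(n)}$ be the families in the proof of Lemma 4 for $D_n$. They are bounded on $X$ uniformly in $n$. For $g\in X_1$, dominated convergence gives

$$(V-V^{(n)})(t,\tau)g=\int_\tau^tV^{(n)}(t,r)\,iN(r)(D-D_n)V(r,\tau)g\,dr\longrightarrow0.$$

Taking adjoints, $U^{(n)}\to U$ weakly. For $x\in X$ with $P_1x=0$, Lemma 6 yields

$$\|Ux\|_{-1/2}\le\liminf_n\big\||D_n|^{-1/2}U^{(n)}x\big\|\le Ce^{CKh}\big\||D|^{-1/2}x\big\|\le Ce^{CKh}\|x\|_{-1/2}.\tag{5.4}$$

Now let $N$ merely satisfy (Z). Let $\kappa=C(\lambda)K$ be the constant of §3, and suppose that $h\le1/(8\kappa)$. Each $N_j$ satisfies (Z) with the same $K$, so (5.4) passes to the limit $U=\lim U_j$. For the lowest block, (3.7) gives

$$\|UP_1x\|_{-1/2}\le C\|P_1x\|_{-1/4}\le C\|x\|_{-1/2}.$$

Thus $U$ is bounded on $X_{-1/2}$, with norm at most $C(\lambda)$.

For $x\in X$, the function $U(t,\tau)x$ is continuous in $X_{-1}$ and bounded in $X_{-3/8}$. It is therefore continuous in $X_{-1/2}$, and by density the same holds for all $x\in X_{-1/2}$. Formula (3.8) now proves the theorem on intervals of length $1/(8\kappa)$. Weak solutions can be concatenated, which gives the global solution and the factor $Ce^{CKt}$. ∎

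**Proof of Theorem 2(b).** Put $\nu=8\kappa$, and assume $s\ne\frac12$. Choose $\bar s\in(0,1)$ with $|\bar s-\frac12|\ge\frac14$, such that $\Phi_{\nu t}(s)$ lies between $\frac12$ and $\bar s$ for $0\le t\le T$.

Let $\kappa h\le\min(\frac18,\frac{\bar s}2)$. Interpolate the bounds

$$U:X_{-1/2}\to X_{-1/2},\qquad U:X_{\bar s-1}\to X_{\bar s-1-\kappa h}.$$

For $r$ between $\frac12$ and $\bar s$, we get $U:X_{r-1}\to X_{r'-1}$, where

$$r'=r-4\kappa h\,|r-\tfrac12|\ge\Phi_{\nu h}(r).$$

The last inequality uses $1-y\ge e^{-2y}$ and $1+y\le e^{2y}$ for $0\le y\le\frac12$. Since $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$, finitely many such steps prove the claim. ∎

## 6. Proof of Theorem 3

**Part (a).** Choose $c:\mathbb R\to[\frac12,\frac32]$, smooth outside $\{0,1\}$ and equal to $1$ outside a compact set, such that for small $|y|$,

$$c(y)=1+y\log|y|,\qquad c(1+y)=1-y\log|y|.$$

The function $y\log|y|$ is Zygmund, and bounded Zygmund functions form an algebra. Hence

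$$A(t,x)=c(x_1-t)^2\,\mathrm{Id}$$

is Zygmund jointly in $(t,x)$.

Fix $\epsilon\in\{1,-1\}$ and put $y=x_1-t$. After translating $x_1$ if necessary, $c=1+\epsilon y\log|y|$ near $y=0$. Take nonzero $g\in C_c^\infty(\mathbb R)$ and $\chi\in C_c^\infty(\mathbb R^{d-1})$, omitting $\chi$ if $d=1$. Define

$$G_n=g\big(n+e^{-\epsilon t}\log y\big)\mathbf 1_{y>0},\qquad v_n=c^{-1/2}G_n\,\chi(x'),\qquad\delta_n(t)=\exp(-ne^{\epsilon t}).$$

Then $G_n=g_t(y/\delta_n(t))$, where $g_t(z)=g(e^{-\epsilon t}\log z)$ belongs to $C_c^\infty(0,\infty)$ and does not depend on $n$. We work on a fixed bounded time interval and take $n$ large. Then $v_n$ is smooth and supported where $y\approx\delta_n(t)$, and

$$(\partial_t+c\,\partial_1)G_n=0.$$

*The error.* Put $L_1=\partial_t^2-\partial_1c^2\partial_1$ and $m=c^{-1/2}$. The transport equation gives

$$L_1G_n=-(\partial_tc+c\,\partial_1c)\,\partial_1G_n,$$

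$$2\big(\partial_tm\,\partial_tG_n-c^2\,\partial_1m\,\partial_1G_n\big)=m(\partial_tc+c\,\partial_1c)\,\partial_1G_n.$$

These two contributions cancel in $L_1(mG_n)$. With primes denoting derivatives in $y$, we are left with

$$Lv_n=G_n\chi\,\big((1-c^2)m'\big)'-c^{3/2}G_n\Delta\chi.$$

Near $y=0$ we have $1-c^2=O(y|\log y|)$, $|c'|+|m'|=O(|\log y|)$ and $m''=O(1/y)$. Therefore

$$\|Lv_n(t)\|_{L^2}\le Cn^2\delta_n(t)^{1/2}.\tag{6.1}$$

Let $u_n$ solve $Lu_n=0$ with $u_n[0]=v_n[0]$. By (6.1) and Theorem 2(a),

$$\|u_n(t)-v_n(t)\|_{H^{1/2}}\to0.\tag{6.2}$$

*The initial norm.* For $0<s\le1$, interpolation between $L^2$ and $H^1$ gives $\|v_n(0)\|_{H^s}\le C\delta_n(0)^{1/2-s}$. Also,

$$\partial_tv_n=-\partial_1v_n+m\chi(1-c)\partial_1G_n,$$

and the last term has $L^2$ norm $O(n\delta_n^{1/2})$. Hence

$$\|v_n[0]\|_{\mathcal H^s}\le C\delta_n(0)^{1/2-s}.\tag{6.3}$$

*The norm at time $t$.* Put $\delta=\delta_n(t)$, and let $\Pi_n$ be the Fourier projection onto $\{1\le\delta|\xi_1|\le2,\ |\xi'|\le1\}$. The Fourier transforms of $g_t$ and $\chi$ are nonzero entire functions, and $m\to1$ uniformly on the support of $v_n$. Thus $\|\Pi_nv_n(t)\|_{L^2}\gtrsim\delta^{1/2}$. By (6.2), $\|\Pi_n(u_n-v_n)(t)\|_{L^2}=o(\delta^{1/2})$. It follows that

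$$\min\big(\|u_n(t)\|_{H^r},\|v_n(t)\|_{H^r}\big)\gtrsim\delta_n(t)^{1/2-r}.\tag{6.4}$$

Insert (6.3) and (6.4) into the assumed estimate and let $n\to\infty$. This forces

$$e^{\epsilon t}\big(r-\tfrac12\big)\le s-\tfrac12.$$

Both signs of $\epsilon$ are available, so $r\le\Phi_t(s)$.

A loss-free estimate for any real $s\ne\frac12$ could be interpolated with Theorem 2(a). It would give one for some index in $(0,1)\setminus\{\frac12\}$, which we have just excluded. ∎

The test functions $v_n$ also directly violate the a priori estimate (1.1) with $\kappa=0$, for every $s\in(0,1]\setminus\{\frac12\}$. Indeed, take $\epsilon=\operatorname{sgn}(s-\frac12)$. By (6.1) and (6.3), the right side is $o(\delta_n(t)^{1/2-s})$, which contradicts (6.4).

**Part (b).** Let $s^*$ be the upper limit in question, and let $s^*<\gamma<r$. Put

$$e_n(y)=n^{-\gamma}\sin ny,\qquad A_n=1+e_n(x-t)\qquad(n\ge2).$$

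These coefficients are uniformly Lipschitz. When $s^*=\alpha+\beta$, they are also uniformly bounded in $C_t^\beta C_x^\alpha$.

Fix a nonzero $g\in C_c^\infty(\mathbb R)$, and let $v_n=(g-\frac t2e_ng')(x-t)$. Direct computation gives

$$\partial_t^2v_n-\partial_x(A_n\partial_xv_n)=\tfrac t2\big(e_n(e_ng')'\big)'.$$

The right side has $H^{-1/2}$ norm $O(n^{3/2-2\gamma})$, which is $o(n^{1/2-\gamma})$ because $\gamma>1$. Also, $v_n[0]$ differs from $(g,-g')$ by $O(n^{-\gamma})$ in $\mathcal H^{1/2}$.

By Theorem 2(a), the solution $u_n$ with the fixed data $(g,-g')$ satisfies $\|u_n(t)-v_n(t)\|_{H^{1/2}}=o(n^{1/2-\gamma})$. Projecting onto $n/2\le|\xi|\le2n$ gives, for every fixed $t>0$,

$$\|u_n(t)\|_{H^r}\gtrsim n^{r-\gamma}\to\infty.$$

So (1.1) cannot hold with uniform constants for any $s>s^*$, since $s-\kappa t>s^*$ for small $t$. ∎

## 7. Backward uniqueness without spatial regularity

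The first question of §1.1 has a parabolic counterpart. Lions and Malgrange [LM] proved backward uniqueness for symmetric coefficients that are Lipschitz in $t$ and bounded in $x$. Del Santo and Prizzi allowed any modulus of continuity $\omega$ in $t$ satisfying the Osgood condition

$$\int_0^1\frac{dh}{\omega(h)}=\infty.\tag{7.1}$$

They assumed $C^2$ regularity in $x$ in [DP1], and Lipschitz regularity in [DP2]. The best result I know is that of Del Santo, Jäh and Paicu [DJP]. It requires the spatial modulus $\sqrt{\omega(h^2)}$, together with technical conditions. Condition (7.1) cannot be weakened, even for coefficients smooth in $x$ [Ma, DP1].

We remove the spatial hypothesis. The proof freezes the coefficients and uses the Dirichlet quotient of Agmon and Nirenberg [AN]. Steps of length inverse to the frequency were used by Jeznach [J] for elliptic unique continuation.

**Theorem 7.** *Let $\mathsf V\subset\mathsf H\subset\mathsf V'$ be a Gelfand triple of Hilbert spaces, and write $|\cdot|$ for the norm of $\mathsf H$. Let $\mathcal A(t):\mathsf V\to\mathsf V'$ be symmetric, uniformly bounded and uniformly coercive. Assume that*

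$$\|\mathcal A(t)-\mathcal A(\tau)\|\le\omega(|t-\tau|),$$

*where $\omega$ is continuous, increasing and concave, $\omega(0)=0$, and (7.1) holds. Let $u\in L^2(0,T;\mathsf V)\cap H^1(0,T;\mathsf V')$ satisfy*

$$u'+\mathcal A(t)u=f,\qquad|f(t)|\le C_0\|u(t)\|_{\mathsf V}\quad\text{a.e.}$$

*If $u(T)=0$, then $u=0$.*

This covers $\partial_tu=\operatorname{div}(A\nabla u)+b\cdot\nabla u+cu$ on any open set, with Dirichlet or Neumann conditions. Here $b$ and $c$ are bounded, and $A$ is Hermitian, uniformly elliptic and Osgood in $t$ with values in $L_x^\infty$.

*Proof.* Suppose that $u\ne0$. After shrinking and translating the interval, we may assume that $u(t)\ne0$ on $[0,T)$ and $u(T)=0$. Put

$$Q_u=\langle\mathcal A(t)u,u\rangle/|u|^2.$$

This function is locally integrable on $[0,T)$ and bounded below by a positive constant. Hence

$$\Big|\frac d{dt}\log|u|\Big|\le Q_u+CQ_u^{1/2}\le CQ_u.\tag{7.2}$$

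It follows that $\int_0^TQ_u=\infty$. Define $t_0=0$ and $t_n\uparrow T$ by $\int_{t_n}^{t_{n+1}}Q_u=1$. Put $h_n=t_{n+1}-t_n$, so that $\sum h_n=T$.

Consider a large $n$ with $h_{n+1}<h_n$. Let $J=[t_n,t_{n+2}]$, and normalize so that $|u(t_n)|=1$. By (7.2), $|u|\approx1$ on $J$. Therefore

$$\int_J\big(\|u\|_{\mathsf V}^2+|f|^2\big)\le C.$$

Let $v$ solve the frozen problem $v'+\mathcal A(t_n)v=f$, with $v(t_n)=u(t_n)$. Then $u-v$ solves the frozen equation with right side $(\mathcal A(t_n)-\mathcal A(t))u$. The energy estimate gives

$$\sup_J|u-v|+\|u-v\|_{L^2(J;\mathsf V)}\le C\omega(h_n).$$

For large $n$ we thus have $|v|\approx1$ on $J$. The quotient $Q_v=\langle\mathcal A(t_n)v,v\rangle/|v|^2$ then satisfies

$$\int_J|Q_u-Q_v|\le C\omega(h_n).\tag{7.3}$$

The frozen operator is self-adjoint in $\mathsf H$, and $f\in L^2(J;\mathsf H)$. So $v'$ and $\mathcal A(t_n)v$ belong to $L^2_{\rm loc}((t_n,t_{n+2}];\mathsf H)$. The vector $g=\mathcal A(t_n)v-Q_vv$ is orthogonal to $v$, and therefore

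$$Q_v'=\frac{2\operatorname{Re}\langle g,f-g\rangle}{|v|^2}\le\frac{|f|^2}{2|v|^2}.$$

Thus $Q_v(t')\le Q_v(t)+C$ for $t_n<t<t'\le t_{n+2}$. Average this over $t\in(t_n,t_{n+1})$ and $t'\in(t_{n+1},t_{n+2})$, and use (7.3):

$$\frac{1-C\omega(h_n)}{h_{n+1}}\le\frac{1+C\omega(h_n)}{h_n}+C.$$

By concavity, $h_n\le C\omega(h_n)$. Hence $h_n-h_{n+1}\le Ch_n\omega(h_n)$. For large $n$ this gives $h_{n+1}\ge h_n/2$, and so $\omega(h_{n+1})\ge\omega(h_n)/2$. Consequently,

$$\int_{h_{n+1}}^{h_n}\frac{dh}{\omega(h)}\le Ch_n.$$

This inequality is trivial when $h_{n+1}\ge h_n$, so it holds for all $n\ge n_0$. Summing gives

$$\int_{h_n}^{h_{n_0}}\frac{dh}{\omega(h)}\le CT.$$

Since $h_n\to0$, this contradicts (7.1). ∎
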